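\documentclass[12pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb,hyperref}

\newcommand{\OO}{\mathcal{O}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\fA}{\mathfrak{A}}
\newcommand{\fM}{\mathfrak{M}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\bx}{\mathbf{x}}
\newcommand{\by}{\mathbf{y}}
\newcommand{\bz}{\mathbf{z}}
\newcommand{\bh}{\mathbf{h}}
\newcommand{\bu}{\mathbf{u}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\meas}{meas}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\title[Cubic forms in 14 variables over number fields]
{Cubic forms in 14 variables over number fields:\\ a short proof}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

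\begin{abstract}
Bernert and Hochfilzer proved that a cubic form in $14$ or more variables over an imaginary quadratic field has a non-trivial zero. We give a short proof of their theorem which is valid over every number field. The new step is van der Corput differencing with dilated shifts. It makes both Weyl's inequality for the cubic sum and the study of the Hessian modulo primes unnecessary.
\end{abstract}

\maketitle

\section{Introduction}

How many variables are needed to guarantee that a cubic form over a number field $K$ has a non-trivial zero? Local obstructions show that nine are not enough, and the expected answer is ten. For $K=\Q$, Davenport~\cite{Dav} proved that $16$ variables suffice, and Heath-Brown~\cite{HB} lowered this to $14$. Recently Bonolis, Browning, Glas and Wang~\cite{BBGW} reached $10$, by a much deeper argument involving the stratification of exponential sums over finite fields.

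For general $K$, the successive bounds were $54$, due to Ramanujam~\cite{Ram}, $17$, due to Ryavec~\cite{Rya}, and $16$, due to Pleasants~\cite{Ple}. Non-singular forms in ten variables were treated by Browning and Vishe~\cite{BV}. Bernert and Hochfilzer~\cite[Theorem~1.1]{BH} carried Heath-Brown's method over to imaginary quadratic fields and obtained $14$ variables there. The purpose of this paper is to give a simpler proof of their theorem. The proof makes no use of the hypothesis on the field, so we obtain the following.

\begin{theorem}\label{thm.main}
Let $K$ be a number field. Every cubic form over $K$ in $s\ge 14$ variables has a zero in $K^s\setminus\{\mathbf 0\}$.
\end{theorem}

This extension was anticipated in~\cite{BH}. To our knowledge it is new when $K$ is neither $\Q$ nor imaginary quadratic. Consequences of the imaginary quadratic case for rational lines, almost prime solutions and pairs of rational cubic forms are derived in~\cite[Sections~1 and~2]{BH}. The bound for pairs has since been improved by Dietmann and Wooley~\cite{DW}.

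The arguments of~\cite{HB} and~\cite{BH} combine Weyl's inequality with an averaged form of van der Corput differencing. To make the two ranges meet, they sharpen the second estimate by averaging over the denominator. This requires the ranks of the Hessian modulo primes and the successive minima of the associated lattices, and it is followed by a case analysis in two parameters.

We explain our alternative for $K=\Q$. Let $S(\alpha)$ be the cubic exponential sum of length $P$. Differencing with shifts $|\bh|\le H$ saves a factor $H^{s/2}$, unless
\begin{equation}\label{eq.introwide}
\|q\alpha\|\le H^2P^{-2}\quad\text{for some } 1\le q\le H^3 .
\end{equation}
We may equally well use the shifts $t\bh$, for any positive integer $t\ll P/H$, and this replaces $\alpha$ by $t\alpha$ in~\eqref{eq.introwide}. For $H\le P^{0.39}$ we show that some $t\alpha$ violates~\eqref{eq.introwide}, unless $\alpha$ satisfies the much stronger condition
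\[
\|q\alpha\|\le H^{7/2}P^{-3}\quad\text{for some } 1\le q\le H^3 .
\]
These $\alpha$ form a set of measure $O(H^{13/2}P^{-3})$, while the saving is at least $H^7$. The resulting pointwise bound covers so much of the minor arcs that the plain form of Heath-Brown's averaging handles the rest. It also yields the convergence of the singular series, with no separate estimate for complete sums.

Over a number field, our minor arc analysis involves only the quantities $\|q\alpha\|$ and never divides by an element of $K\otimes\R$ other than a real scalar. For this reason the two obstructions met in~\cite[Lemmas~3.3 and~5.1]{BH} do not arise.

Apart from the dilation (Lemmas~\ref{lem.dilate} and~\ref{lem.pointwise}), the ideas come from earlier work. The dichotomy of Lemma~\ref{lem.dichotomy} is due to Davenport~\cite{Dav}, and to Pleasants~\cite{Ple} over number fields. We prove it with tangent spaces, as in Rydin Myerson~\cite[Section~1.4]{RM} and~\cite[Section~3]{BBGW}. Sorting the shifts by the rank of the Hessian, and the averaging in Section~\ref{sec.average}, are due to Heath-Brown~\cite{HB}. The isotropy argument in Lemma~\ref{lem.lattice} is the key step of Bernert's proof~\cite{Ber} of Davenport's Shrinking Lemma. Shifts by multiples of an integer are familiar from the $q$-analogue of van der Corput's method~\cite{HBq}, where the integer divides the denominator; ours is coprime to it.

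Beyond textbook material, the only result that we quote is the local theorem of Lewis~\cite{Lew}: \emph{a cubic form in at least ten variables over a finite extension of $\Q_p$ has a non-trivial zero.}

\subsection*{Notation}
Implied constants may depend on $K$, on the form $C$, on the weight $w$ chosen in Section~\ref{sec.circle}, and on the small positive number $\varepsilon$, whose value may vary from line to line. The parameter $P$ is always sufficiently large in terms of these data.

\section{Algebraic Preliminaries}

Let $K$ have degree $n$ and ring of integers $\OO$, and put $K_\R=K\otimes_\Q\R=\prod_{v\mid\infty}K_v$. For $\alpha\in K_\R$ we write $|\alpha|=\max_v|\alpha_v|$, so that $|\alpha\beta|\le|\alpha||\beta|$. Vectors carry the maximum norm. For $H\ge1$ there are $\asymp H^n$ elements $q\in\OO$ with $|q|\le H$.

Let $\tr\colon K_\R\to\R$ be the trace and put $\psi(\alpha)=\exp(2\pi i\tr\alpha)$. The lattice dual to $\OO$ is the $\OO$-module $\OO^*=\{a\in K:\tr(a\OO)\subset\Z\}$. We work on the torus $\TT=K_\R/\OO^*$, with the Lebesgue measure on $K_\R$ scaled so that $\meas\TT=1$. For $m\in\OO$, the integral $\int_\TT\psi(m\alpha)\,d\alpha$ is then $1$ if $m=0$ and $0$ otherwise. For $Q\ge1$ define
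\[
\|\alpha\|=\min_{a\in\OO^*}|\alpha-a|,\qquad
D_Q(\alpha)=\min\{\|q\alpha\|: q\in\OO,\ 0<|q|\le Q\}.
\]
We shall use two families of subsets of $\TT$, both increasing with $H\ge1$:
\[
\fA(H)=\{\alpha: D_{H^3}(\alpha)\le H^2P^{-2}\},\qquad
\fM(H)=\{\alpha: D_{H^3}(\alpha)\le H^{7/2}P^{-3}\}.
\]

\begin{lemma}\label{lem.arcs}
We have $\meas\fA(H)\ll(H^5P^{-2})^n$ and $\meas\fM(H)\ll(H^{13/2}P^{-3})^n$. If $\fA(H)\ne\TT$, then $H\ll P^{2/5}$.
\end{lemma}

\begin{proof}
Multiplication by a non-zero $q\in\OO$ is a surjective endomorphism of $\TT$, so it preserves the measure. Hence $\meas\{\alpha:D_Q(\alpha)\le\delta\}\ll(Q\delta)^n$, which gives the first two bounds. The $\gg Q^n$ points $q\alpha$ with $|q|\le Q/2$ have mutual distances at least $D_Q(\alpha)$ in $\TT$. This gives Dirichlet's bound $D_Q(\alpha)\ll Q^{-1}$, and with it the last assertion.
\end{proof}

\section{The Dichotomy}

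From now on $C\in\OO[x_1,\dots,x_s]$ is a cubic form with $s\ge14$. Its Hessian matrix $M(\bx)=(\partial_i\partial_jC(\bx))_{i,j}$ is symmetric, depends linearly on $\bx$, and satisfies $\bx^TM(\bx)\bx=6C(\bx)$. We write $r(\bx)$ for its rank.

\subsection{Davenport's Geometric Condition}

This is the requirement that
\begin{equation}\label{eq.GC}
\#\{\bh\in\OO^s:|\bh|\le H,\ r(\bh)=r\}\ll H^{nr}\qquad(0\le r\le s,\ H\ge1).
\end{equation}

\begin{lemma}\label{lem.dichotomy}
If $C$ has no non-trivial zero over $K$, then~\eqref{eq.GC} holds.
\end{lemma}

\begin{proof}
Let $V\subset\mathbb A^s$ be the variety on which $M$ has rank at most $r$, and let $\bx\in K^s$ have $r(\bx)=r$. Choose coordinates over $K$ in which $M(\bx)=\left(\begin{smallmatrix}A&0\\0&0\end{smallmatrix}\right)$, with $A$ invertible of size $r$. For $i,j>r$, the minor of $M$ with rows $1,\dots,r,i$ and columns $1,\dots,r,j$ vanishes on $V$. Its value at $\bx+\tau\bu$ is $\tau\det(A)M(\bu)_{ij}$ modulo $\tau^2$. So the tangent space to $V$ at $\bx$ lies in
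\[
U=\{\bu: M(\bu)_{ij}=0\text{ for all }i,j>r\},
\]
a linear space defined over $K$. If $\dim U>r$, then $U$ contains a non-zero $\bu\in K^s$ with $u_1=\dots=u_r=0$. But then $6C(\bu)=\bu^TM(\bu)\bu=0$, contrary to our hypothesis. Hence every component of $V$ through $\bx$ has dimension at most $r$.

It remains to recall the Schwartz--Zippel bound: a fixed affine variety of dimension at most $r$ has $O(L^r)$ points with all coordinates in a given set of size $L$.
\end{proof}

\begin{lemma}\label{lem.local}
If~\eqref{eq.GC} holds, then $C$ has a non-singular zero over every completion $K_v$.
\end{lemma}

\begin{proof}
By the case $r=0$ of~\eqref{eq.GC}, the linear map $\bu\mapsto M(\bu)$ is injective over $K$, and therefore over $K_v$. There is a non-trivial zero $\bu\in K_v^s$, by Lewis's theorem if $v$ is finite and because the degree is odd if $v$ is infinite. If $\bu$ is singular, then
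\[
C(\by+\tau\bu)=C(\by)+\tfrac12\tau\,\by^TM(\bu)\by .
\]
Since $M(\bu)\ne0$, we can choose $\by$ so that this polynomial in $\tau$ has degree one. Its root is simple and so gives a non-singular zero.
\end{proof}

\subsection{The Circle Method}\label{sec.circle}

We assume~\eqref{eq.GC} for the rest of the paper. Choose $\bz=(\bz_v)_{v\mid\infty}\in K_\R^s$ with each $\bz_v$ a non-singular zero of $C$. Some primitive vector in $\Z^s$ has non-zero scalar product with each $\nabla C(\bz_v)$. After a substitution in $\mathrm{GL}_s(\Z)$, which preserves~\eqref{eq.GC}, we may therefore suppose that $\partial_1C(\bz)$ is invertible in $K_\R$. By the inverse function theorem, the map
\begin{equation}\label{eq.chart}
\bx\longmapsto(C(\bx),x_2,\dots,x_s)
\end{equation}
is a diffeomorphism with Lipschitz inverse on a small open ball $\mathcal B\subset K_\R^s$ about $\bz$. After rescaling, this gives
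\begin{equation}\label{eq.lipschitz}
|h_1|\ll P^{-2}|C(\bx+\bh)-C(\bx)|+\max_{i\ge2}|h_i|\qquad(\bx,\ \bx+\bh\in P\mathcal B).
\end{equation}
Fix a smooth function $w\ge0$ with compact support in $\mathcal B$ and with $w(\bz)>0$. Put
\[
S(\alpha)=\sum_{\bx\in\OO^s}w(\bx/P)\psi(\alpha C(\bx)),\qquad
N(P)=\sum_{\substack{\bx\in\OO^s\\ C(\bx)=0}}w(\bx/P)=\int_\TT S(\alpha)\,d\alpha .
\]

\begin{theorem}\label{thm.asymptotic}
If $s\ge14$ and~\eqref{eq.GC} holds, then $P^{-n(s-3)}N(P)$ tends to a positive limit as $P\to\infty$.
\end{theorem}

In particular $N(P)\to\infty$, so Theorem~\ref{thm.main} follows on clearing denominators and applying Lemma~\ref{lem.dichotomy}. We deduce Theorem~\ref{thm.asymptotic} from the following minor arc estimate, whose proof occupies Sections~\ref{sec.aux} to~\ref{sec.minor}.

\begin{theorem}\label{thm.minor}
If $s\ge14$ and~\eqref{eq.GC} holds, then uniformly for $1\le R\le P^{0.39}$ we have
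\[
\int_{\TT\setminus\fM(R)}|S(\alpha)|\,d\alpha\ll P^{n(s-3)}\bigl(R^{-n/2}+P^{-n/200}\bigr).
\]
\end{theorem}

\subsection{The major arcs}

Fix $R\ge1$. For $\gamma\in K/\OO^*$, let $\Omega_\gamma(R)$ be the set of $\beta\in K_\R$ such that $|q\beta|\le R^{7/2}$ for some $q\in\OO$ with $0<|q|\le R^3$ and $q\gamma\in\OO^*$. These sets are bounded and independent of $P$, and all but finitely many are empty. For large $P$, the set $\fM(R)$ is therefore the disjoint union of the sets $\gamma+P^{-3}\Omega_\gamma(R)$. Note also that each $\Omega_\gamma(R)$ increases to $K_\R$ as $R\to\infty$.

Let $k$ be any positive integer with $k\gamma\in\OO^*$, and put
\[
S_\gamma=k^{-ns}\sum_{\bx\in(\OO/k\OO)^s}\psi(\gamma C(\bx)),\qquad
I(\beta)=\int_{K_\R^s}w(\bx)\psi(\beta C(\bx))\,d\bx,
\]
where $d\bx$ is scaled so that $\OO^s$ has covolume one. The value of $S_\gamma$ does not depend on $k$. Splitting $S(\gamma+P^{-3}\beta)$ into residue classes modulo $k$ produces Riemann sums for $I(\beta)$, so $P^{-ns}S(\gamma+P^{-3}\beta)\to S_\gamma I(\beta)$ as $P\to\infty$. Bounded convergence gives
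\begin{equation}\label{eq.major}
\lim_{P\to\infty}P^{-n(s-3)}\int_{\fM(R)}S(\alpha)\,d\alpha=\sum_\gamma S_\gamma\int_{\Omega_\gamma(R)}I(\beta)\,d\beta,
\end{equation}
and the same formula holds with $S$, $S_\gamma$ and $I$ replaced by their absolute values.

Theorem~\ref{thm.minor} with $R=1$, together with the trivial bound on $\fM(1)$, shows that $\int_\TT|S|\ll P^{n(s-3)}$. Letting $R\to\infty$ in the formula with absolute values, we find that $\sum_\gamma|S_\gamma|\cdot\int|I|$ is finite. Neither factor vanishes, since $S_0=1$ and $I$ is continuous with $I(0)>0$. Hence
\[
\mathfrak S=\sum_{\gamma\in K/\OO^*}S_\gamma\qquad\text{and}\qquad\mathfrak I=\int_{K_\R}I(\beta)\,d\beta
\]
converge absolutely. Letting first $P$ and then $R$ tend to infinity in~\eqref{eq.major} and Theorem~\ref{thm.minor}, we obtain $P^{-n(s-3)}N(P)\to\mathfrak S\mathfrak I$.

Positivity follows in the usual way. The substitution~\eqref{eq.chart} expresses $I$ as the Fourier transform of a smooth compactly supported function $g$ on $K_\R$ with $g(0)>0$. By Fourier inversion, $\mathfrak I>0$. By the Chinese remainder theorem, $S_{\gamma+\gamma'}=S_\gamma S_{\gamma'}$ whenever $\gamma$ and $\gamma'$ have coprime orders. Thus $\mathfrak S$ is the absolutely convergent product, over the rational primes $p$, of the factors
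\[
\lim_{j\to\infty}\sum_{\gamma\in p^{-j}\OO^*/\OO^*}S_\gamma
=\lim_{j\to\infty}p^{-jn(s-1)}\#\{\bx\in(\OO/p^j\OO)^s:C(\bx)=0\}.
\]
Each factor is positive, by Lemma~\ref{lem.local} and Hensel's lemma at the places above $p$. So $\mathfrak S>0$, and Theorem~\ref{thm.asymptotic} is reduced to Theorem~\ref{thm.minor}.

\section{Auxiliary Diophantine Inequalities}\label{sec.aux}

The first lemma of this section will bound the quadratic sums that arise from differencing.

\begin{lemma}\label{lem.lattice}
Let $1\le H\le Y$ and $1\le r\le s$. Let $A$ be a non-singular symmetric $r\times r$ matrix over $\OO$ with entries $O(Y)$, and let $\beta\in K_\R$ represent a point outside $\fA(H)$. Then
\[
\sum_{\by\in\OO^r}\ \sum_{\bu\in(\OO^*)^r}\bigl(1+P^{-1}|\by|+P|\beta A\by-\bu|\bigr)^{-2nr-1}\ll\Bigl(\frac{PY}{H^3}\Bigr)^{nr}.
\]
\end{lemma}

\begin{proof}
The points $\lambda=(P^{-1}\by,\,P(\beta A\by-\bu))$ form a lattice $\Lambda$ in $K_\R^{2r}\cong\R^{2nr}$. Put $\rho=H^3/(PY)$. By Lemma~\ref{lem.arcs} we have $\rho\le H^2/P\ll1$.

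We first show that $|\lambda|\gg\rho$ for all non-zero $\lambda\in\Lambda$. If $\by=\mathbf0$, then $|\lambda|\gg P$. Otherwise $A\by$ has a non-zero coordinate $q\in\OO$. If $|q|>H^3$, then $|\by|\gg H^3/Y$, and so $|\lambda|\gg\rho$. If $|q|\le H^3$, then $|\lambda|\ge P\|q\beta\|>H^2/P\ge\rho$.

Next consider the non-degenerate alternating real form
\[
\omega\bigl((\xi,\eta),(\xi',\eta')\bigr)=\tr(\xi\cdot\eta'-\xi'\cdot\eta)
\]
on $K_\R^{2r}$. As $A$ is symmetric, we have $\omega(\lambda,\lambda')=\tr(\by'\cdot\bu-\by\cdot\bu')\in\Z$ for $\lambda,\lambda'\in\Lambda$. If $c>0$ is a small enough constant, this integer vanishes whenever $|\lambda|,|\lambda'|\le c$. So the lattice points with $|\lambda|\le c$ span an isotropic subspace, which has dimension at most $nr$. Their mutual distances are $\gg\rho$, so there are $O(\rho^{-nr})$ of them. On taking differences, we see that every ball of radius $c/2$ contains $O(\rho^{-nr})$ points of $\Lambda$. Hence $\sum_{\lambda\in\Lambda}(1+|\lambda|)^{-2nr-1}\ll\rho^{-nr}$, as required.
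\end{proof}

The second lemma supplies the dilation.

\begin{lemma}\label{lem.dilate}
Let $1\le H\le P^{0.39}$ and $\alpha\notin\fM(H)$. Then there is a positive integer $t\ll P/H$ with $t\alpha\notin\fA(H)$.
\end{lemma}

\begin{proof}
Write $Q=H^3$, $\delta=H^2P^{-2}$ and $d=D_Q(\alpha)$, so that $d>H^{7/2}P^{-3}$. If $d>\delta$ we take $t=1$, so suppose that $d\le\delta$. Lift $\alpha$ to $K_\R$, and choose $q\in\OO$ and $a\in\OO^*$ with $0<|q|\le Q$ and $|q\alpha-a|=d$.

Let $p$ be the least prime not dividing the norm of $q$. This norm has absolute value at most $H^{3n}$, so $p\ll\log 2H$ by Chebyshev's estimate. Let $t$ be the power of $p$ for which $\delta<td\le p\delta$. Then
\[
t\le p\delta/d<pPH^{-3/2}\ll P/H .
\]
Suppose that $t\alpha\in\fA(H)$, say $|q't\alpha-a'|\le\delta$ with $q'\in\OO$, $0<|q'|\le Q$ and $a'\in\OO^*$. Then
\[
|qa'-q'ta|=|q't(q\alpha-a)-q(q't\alpha-a')|\le(p+1)Q\delta\ll P^{-1/20}\log P .
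\]
Since $qa'-q'ta$ lies in the lattice $\OO^*$ and $P$ is large, it follows that $qa'=q'ta$. By the choice of $p$ there are $b,b'\in\OO$ with $bq+b't=1$, and so $a'=t(bq'a+b'a')\in t\OO^*$. Therefore $\|q'\alpha\|\le|q'\alpha-a'/t|\le\delta/t<d$, which contradicts the definition of $d$.
\end{proof}

\section{Pointwise van der Corput Differencing}

Let $\cH\subset\OO^s$ be a non-empty set of vectors of size $O(P)$. Then
\[
\#\cH\cdot S(\alpha)=\sum_{\bx\in\OO^s}\sum_{\bh\in\cH}w\Bigl(\frac{\bx+\bh}P\Bigr)\psi(\alpha C(\bx+\bh)),
\]
and only $O(P^{ns})$ vectors $\bx$ contribute. The Cauchy--Schwarz inequality gives
\begin{equation}\label{eq.vdc}
|S(\alpha)|^2\ll\frac{P^{ns}}{(\#\cH)^2}\sum_{\bh,\bh'\in\cH}T(\bh-\bh',\alpha),
\end{equation}
where the double sum is real and non-negative, and
\[
T(\bh,\alpha)=\sum_{\bx\in\OO^s}w\Bigl(\frac{\bx+\bh}P\Bigr)w\Bigl(\frac{\bx}P\Bigr)\psi\bigl(\alpha(C(\bx+\bh)-C(\bx))\bigr).
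\]
We need only one estimate for these sums.

\begin{lemma}\label{lem.T}
Let $1\le H\le Y$, and let $t$ be a positive integer with $t\alpha\notin\fA(H)$. Then
\[
\sum_{|\bh|\le Y}|T(t\bh,\alpha)|\ll P^{ns}(Y/H)^{3ns/2}.
\]
\end{lemma}

\begin{proof}
It suffices to show that
\begin{equation}\label{eq.T}
T(t\bh,\alpha)\ll P^{ns}(Y/H^3)^{nr/2}\qquad(|\bh|\le Y,\ r(\bh)=r),
\end{equation}
since by~\eqref{eq.GC} the vectors of rank $r$ then contribute $O(P^{ns}(Y/H)^{3nr/2})$ in total.

The case $r=0$ is trivial. For $r\ge1$, the symmetric matrix $M(\bh)$ has a non-singular principal $r\times r$ submatrix $A$. Fix the $s-r$ coordinates of $\bx$ whose indices do not occur in $A$, in one of $O(P^{n(s-r)})$ ways. What remains of $T(t\bh,\alpha)$ is a sum
\[
\Theta=\sum_{\bx\in\OO^r}W(\bx/P)\psi(\alpha f(\bx)).
\]
Here $f$ is a quadratic polynomial with Hessian matrix $tA$, and $W$ is a real smooth function whose support and derivatives are bounded uniformly in all parameters. In particular $f(\bx+\by)-f(\bx)-t\bx\cdot A\by$ is independent of $\bx$. Squaring, and then applying Poisson summation in $\bx$, we obtain
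\begin{align*}
|\Theta|^2&\le\sum_{|\by|\ll P}\Bigl|\sum_{\bx\in\OO^r}W\Bigl(\frac{\bx+\by}P\Bigr)W\Bigl(\frac{\bx}P\Bigr)\psi(t\alpha\,\bx\cdot A\by)\Bigr|\\
&\ll P^{nr}\sum_{|\by|\ll P}\ \sum_{\bu\in(\OO^*)^r}\bigl(1+P|t\alpha A\by-\bu|\bigr)^{-2nr-1}.
\end{align*}
Lemma~\ref{lem.lattice} with $\beta=t\alpha$ now gives $|\Theta|^2\ll P^{2nr}(Y/H^3)^{nr}$, and~\eqref{eq.T} follows.
\end{proof}

\begin{lemma}\label{lem.pointwise}
If $1\le H\le P^{0.39}$ and $\alpha\notin\fM(H)$, then $S(\alpha)\ll P^{ns}H^{-ns/2}$.
\end{lemma}

\begin{proof}
Take $t$ from Lemma~\ref{lem.dilate}. As $tH\ll P$, we may apply~\eqref{eq.vdc} to the set $\cH=\{t\bh:\bh\in\OO^s,\ |\bh|\le H\}$. By Lemma~\ref{lem.T} with $Y=2H$,
\[
|S(\alpha)|^2\ll P^{ns}H^{-ns}\sum_{|\bh|\le2H}|T(t\bh,\alpha)|\ll P^{2ns}H^{-ns}.\qedhere
\]
\end{proof}

\section{Van der Corput on average}\label{sec.average}

Following Heath-Brown~\cite{HB}, we now let the first coordinate of the shift be as large as $P$. Integration over $\alpha$ will remove the long shifts again.

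\begin{lemma}\label{lem.average}
For $H\ge1$ and $E=\fA(4H)\setminus\fA(2H)$ we have
\[
\int_E|S(\alpha)|\,d\alpha\ll P^{n(s-3)+\varepsilon}\bigl(PH^{11-s}\bigr)^{n/2}.
\]
\end{lemma}

\begin{proof}
We may assume that $E$ is not empty, so that $H\ll P^{2/5}$. Put $\kappa=H^{-1}P^{-2}$. Since $|D_Q(\alpha+\beta)-D_Q(\alpha)|\le Q|\beta|$, for $\alpha\in E$ and $|\beta|\le2\kappa$ we have
\[
D_{H^3}(\alpha+\beta)>(4-2)H^2P^{-2},\qquad D_{64H^3}(\alpha+\beta)\le(16+128)H^2P^{-2}.
\]
Thus the $2\kappa$-neighbourhood of $E$ lies in $\fA(12H)\setminus\fA(H)$.

Fix a smooth function $\phi\ge0$ on $K_\R$ with integral $1$ and support in $|\beta|<1$. Let $E'$ be the open $\kappa$-neighbourhood of $E$ in $\TT$, and put $F(\alpha)=\int\mathbf 1_{E'}(\alpha-\kappa\beta)\phi(\beta)\,d\beta$. Then
\begin{equation}\label{eq.F}
\mathbf 1_E\le F\le\mathbf 1_{\fA(12H)\setminus\fA(H)},
\end{equation}
and for $m\in\OO$ and any fixed $B>0$ we have
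\begin{equation}\label{eq.Fhat}
\Bigl|\int_\TT F(\alpha)\psi(m\alpha)\,d\alpha\Bigr|\le\Bigl|\int_{K_\R}\phi(\beta)\psi(\kappa m\beta)\,d\beta\Bigr|\ll_B(1+\kappa|m|)^{-B}.
\end{equation}

Let $\cH$ consist of the $\bh\in\OO^s$ with $|h_1|\le P$ and $|h_2|,\dots,|h_s|\le H$. Multiplying~\eqref{eq.vdc} by $F$ and integrating, we get
\[
\int_E|S(\alpha)|^2\,d\alpha\ll\frac{P^{ns}}{(PH^{s-1})^n}\sum_{\bh\in\cH-\cH}\Bigl|\int_\TT F(\alpha)T(\bh,\alpha)\,d\alpha\Bigr| .
\]
Put $Y=2HP^\varepsilon$. If $|h_1|>Y$, then~\eqref{eq.lipschitz} shows that every frequency $m=C(\bx+\bh)-C(\bx)$ occurring in $T(\bh,\alpha)$ satisfies $\kappa|m|\gg P^\varepsilon$. By~\eqref{eq.Fhat}, these $\bh$ contribute $O(1)$ to the sum. The remaining $\bh$ satisfy $|\bh|\le Y$. By~\eqref{eq.F} and Lemma~\ref{lem.T} with $t=1$, they contribute $O(P^{ns+\varepsilon}\meas\fA(12H))$. Lemma~\ref{lem.arcs} therefore gives
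\[
\int_E|S(\alpha)|^2\,d\alpha\ll P^{2ns+\varepsilon}(PH^{s-1})^{-n}(H^5P^{-2})^n .
\]
As $\meas E\ll(H^5P^{-2})^n$, the lemma follows from the Cauchy--Schwarz inequality.
\end{proof}

\section{The minor arcs}\label{sec.minor}

We can now prove Theorem~\ref{thm.minor}. Put $H_1=P^{0.34}$ and $H_2=P^{0.39}$, and recall that $s\ge14$. The set $\TT\setminus\fM(R)$ is covered by
\[
\fM(H_2)\setminus\fM(R),\qquad\fA(2H_1)\setminus\fM(H_2)\qquad\text{and}\qquad\TT\setminus\fA(2H_1).
\]

The first set is covered by the sets $\fM(2H)\setminus\fM(H)$ with $H=2^jR\le H_2$ and $j\ge0$. By Lemmas~\ref{lem.arcs} and~\ref{lem.pointwise}, its contribution to the integral of $|S|$ is
\[
\ll\sum_H(H^{13/2}P^{-3})^nP^{ns}H^{-7n}\ll P^{n(s-3)}R^{-n/2}.
\]
By the same two lemmas, the second set contributes
\[
\ll(H_1^5P^{-2})^nP^{ns}H_2^{-7n}=P^{n(s-3)-3n/100}.
\]
The third set is the union of the sets $\fA(4H)\setminus\fA(2H)$ with $H=2^jH_1$ and $j\ge0$. By Lemma~\ref{lem.average}, it contributes
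\[
\ll P^{n(s-3)+\varepsilon}(PH_1^{-3})^{n/2}=P^{n(s-3)-n/100+\varepsilon}.
\]
Adding the three bounds proves Theorem~\ref{thm.minor}, and hence Theorems~\ref{thm.asymptotic} and~\ref{thm.main}.\qed

\end{document}
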